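\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\epsi}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\opt}{\mathrm{OPT}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Randomization Is Necessary for Constrained Maximization of Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Randomized and deterministic algorithms for submodular maximization are separated by a polynomial factor in the value oracle model. For an explicit family of downward-closed constraints on $n$ elements, a randomized polynomial-time algorithm has ratio $1-1/e-\epsi$ on every monotone submodular function. Every deterministic algorithm with $n^C$ queries has ratio $n^{-\Omega(1/C)}$ on this family, even for matroid rank functions and with unlimited computation. For a non-explicit family, a polynomial loss persists up to $2^{n^{\Omega(1)}}$ queries. In the other direction, the guarantee of continuous greedy followed by any monotone contention resolution scheme is matched, up to $\epsi$, with polynomially many deterministic queries. Consequently, among constraints with a monotone $c$-balanced scheme, the largest factor that randomization can gain for monotone objectives is $\Theta(1/c)$.
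\end{abstract}

\section{Introduction}
Let $U$ be a ground set of $n$ elements. A function $f:2^U\to\mathbb R_{\ge0}$ is \emph{submodular} if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B\subseteq U$, and \emph{monotone} if adding elements never lowers its value. The problem considered here is to maximize such a function, accessed through a value oracle, over a downward-closed family of feasible sets. Coverage, facility location and welfare problems all have this form.

Many of the best ratios for this problem were first obtained with randomization. These algorithms are hard to derandomize, because their random choices must be good for an exponentially large object that is seen only through queries. Buchbinder and Feldman \cite{BF18} asked whether randomization is inherently necessary for good approximation ratios in submodular maximization. They also asked whether algorithms based on the multilinear extension can be derandomized.

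Subsequent work has suggested that randomness is dispensable. Kuhnle \cite{K19} obtained a deterministic ratio of $1/4-\epsi$ in nearly linear time for non-monotone functions under a cardinality constraint, and this was later raised to $0.377-\epsi$ \cite{CNPK}. Under a matroid constraint, deterministic algorithms now reach $1-1/e-\epsi$ for monotone functions \cite{BF24} and $0.401$ in general \cite{CLSZ}. Each of these results uses the structure of its constraint. This work asks whether they are instances of a general principle.

\subsection*{Contributions}
The main result (Theorem \ref{thm:main}) is that no general derandomization exists. A class of \emph{catalog constraints} is introduced: one of exponentially many price lists is selected, and items are bought from it within a budget. On these constraints, the randomized algorithm SeededGreedy (Alg.~\ref{alg:sg}) has ratio $1-1/e-\epsi$ for every monotone submodular function, in polynomial time and with high probability. A constant ratio follows for non-monotone functions. By contrast, deterministic algorithms with polynomially many queries lose a polynomial factor. For explicit catalog constraints, any constant deterministic ratio requires $n^{\Omega(\log n)}$ queries. For catalog constraints defined by a random table, a polynomial factor is lost even with $2^{n^{1/200}}$ queries. The lower bounds are unconditional, and the deterministic algorithm is given the whole constraint for free.

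The second result (Theorem \ref{thm:crs}) limits where such a separation can occur. For monotone objectives, the ratio of the relaxation-and-rounding framework of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ} is attained, up to $\epsi$, with polynomially many deterministic queries, whatever the constraint. Randomization therefore gains at most a factor $O(1/c)$ when a monotone $c$-balanced contention resolution scheme exists. Catalog constraints show that this bound is tight. Table \ref{tab} summarizes the results.

Catalog constraints are designed for the separation, and no separation is claimed for cardinality or matroid constraints. Theorem \ref{thm:crs} bounds the number of queries, which is the measure of efficiency used in \cite{K19}; it does not bound the computation between queries.

\begin{table}[t]
\centering\small
\caption{Ratios for monotone objectives. Polynomially many queries are used unless stated otherwise.}\label{tab}
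\begin{tabular}{|l|l|l|}
\hline
\textbf{Constraint} & \textbf{Randomized} & \textbf{Deterministic}\\ \hline
Matroid & $1-1/e$ \cite{CCPV} & $1-1/e-\epsi$ \cite{BF24}\\ \hline
Monotone $(b,c)$-scheme & $c(1-e^{-b})-\epsi$ \cite{CVZ} & $c(1-e^{-b})-\epsi$ (Thm.~\ref{thm:crs})\\ \hline
Explicit catalog & $1-1/e-\epsi$ (Thm.~\ref{thm:rand}) & $\le n^{-\Omega(1/C)}$ with $n^C$ queries (Thm.~\ref{thm:main})\\ \hline
Random catalog & $1-1/e-\epsi$ (Thm.~\ref{thm:rand}) & $\le n^{-\Omega(1)}$ with $2^{n^{1/200}}$ queries (Thm.~\ref{thm:main})\\ \hline
\end{tabular}
\end{table}

\paragraph{Organization}
Section \ref{sec:cat} defines catalog constraints, and Section \ref{sec:alg} contains the two algorithms. The lower bound and the separation are proved in Section \ref{sec:hard}. The codes behind the constraints are built in Appendix \ref{apx:codes}, and Theorem \ref{thm:crs} is proved in Appendix \ref{apx:crs}.

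\subsection*{Related Work}
Buchbinder and Feldman \cite{BF18} derandomized double greedy and random greedy by maintaining distributions of small support. Their extended multilinear extension \cite{BF25} works with unions of a few independently activated sets, and it underlies the deterministic matroid algorithm of \cite{CLSZ}. Such unions are also used for Theorem \ref{thm:crs}. There they are combined with the correlation-inequality analysis of contention resolution \cite{CVZ}, and with the observation of Ben-David et al.\ \cite{BBKTW} that a randomized strategy which withstands an adaptive adversary can be made deterministic.

Randomization is known to help in restricted models, such as online maximization with free disposal \cite{CHJKT} and maximization with constant recourse \cite{DFL}. Deterministic non-adaptive algorithms are studied in \cite{AUV}. For offline algorithms with unrestricted adaptive queries, no separation by even a constant factor appears to have been known.

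The lower bound draws on several earlier ideas. Its matroids are a variant of those that Balcan and Harvey \cite{BH} built to prove hardness of learning; here they are grown online by an adversary. The use of expansion to separate deterministic from randomized search goes back to Lov\'asz et al.\ \cite{LNNW}, and the repair step of the adversary resembles the closure operation of Alekhnovich and Razborov \cite{AR}. The explicit code combines the lossless expanders of Kalev and Ta-Shma \cite{KT} with list decoding of Reed--Solomon codes concatenated with Hadamard codes \cite{GS99,GS00}.

Goemans et al.\ \cite{GHIM} deterministically approximate a monotone submodular function on all sets within a factor $O(\sqrt n\log n)$, using polynomially many queries. Hence no constraint can force more than a polynomial loss in the query model.

\subsection*{Preliminaries}
Write $[m]=\{1,\dots,m\}$ and $f(A\mid B)=f(A\cup B)-f(B)$. A \emph{constraint} is a nonempty downward-closed family $\cI\subseteq2^U$. The letter $O$ denotes an optimal set, and $\opt=f(O)$. A \emph{deterministic query algorithm} is a decision tree that may depend arbitrarily on $\cI$, queries values of $f$, and outputs a member of $\cI$. When running time is discussed, real arithmetic has unit cost. ``With high probability'' (w.h.p.) means with probability $1-2^{-\Omega(n)}$.

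Let $P\subseteq[0,1]^U$ be a polytope containing the indicator vectors of $\cI$, and let $b,c\in[0,1]$. A \emph{monotone $(b,c)$-balanced contention resolution scheme} \cite{CVZ} assigns to each $y\in bP$ and $A\subseteq U$ a random feasible set $\pi_y(A)\subseteq A$, subject to two conditions. First, $\Pr[v\in\pi_y(A\cup\{v\})]$ is nonincreasing in $A$. Second, if $y_v>0$ and $A$ contains each element $v'$ independently with probability $y_{v'}$, then this probability is at least $c$ on average. A $(1,c)$-balanced scheme is called $c$-balanced.

\section{Catalog Constraints}\label{sec:cat}
Fix an accuracy parameter $\gamma$ such that $1/\gamma\ge32$ is an integer. For integers $g\ge2$ and $u\ge8$, let
\[
H=g^{1/\gamma},\qquad k=H^{12u},\qquad p=\text{the least prime}\ge k^4,\qquad \F=\F_p,\qquad \Sigma=\F^{2Hk}.
\]
Members of $\Sigma$ are called \emph{seeds}. A \emph{code} is a sequence of maps $C_1,\dots,C_t:\Sigma\to\F^{H\times k}$, where $p^{41}/2\le t\le p^{41}$. The ground set is $U=[t]\times[k]\times\F$, so that $k\le n\le k^{170}$. No attempt is made to optimize exponents.

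The $i$th \emph{block} is $U_i=\{i\}\times[k]\times\F$. A \emph{row} of block $i$ is a set $\{(i,j,y_j):j\in[k]\}$ with $y\in\F^k$. The matrix $C_i(s)$ gives the seed $s$ its $H$ rows $R_{i,1}(s),\dots,R_{i,H}(s)$ in block $i$. Rows of seeds are always counted by their indices $(i,a,s)$, even if two of them coincide as sets.

The \emph{catalog} of a seed $s$ offers three kinds of items:
\begin{itemize}
\item each singleton, at price $g/k$;
\item each \emph{prefix} $P_{i,h}(s)=R_{i,1}(s)\cup\dots\cup R_{i,h}(s)$, for $i\in[t]$ and $h\in[H]$, at price $h^\gamma$;
\item each block $U_i$, at price $g=H^\gamma$.
\end{itemize}
A set is feasible for the \emph{catalog constraint} if it is covered by items of a single catalog whose total price is at most $t$. A seed and a list of items thus certify feasibility. SeededGreedy produces such a certificate and needs no membership test.

For $K\subseteq\Sigma$, a row of a seed in $K$ is \emph{crowded in $K$} if it shares more than $k/H^{11}$ elements with another row of a seed in $K$. The following properties of a code are needed.
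\begin{itemize}
\item \textbf{Uniform.} For a uniformly random seed $s$, $\Pr[C_i(s)=y]\ge(1-\gamma)p^{-Hk}$ for all $i$ and $y$.
\item \textbf{Decodable.} Let $x\ne x'$ be positions in $[H]\times[k]$, and let $\phi_i,\psi_i:\F\to[-1,1]$ have mean zero for each $i\in[t]$. Then in time polynomial in $n$, a list can be computed that contains every seed $s$ with
\[ \frac1t\sum_{i}\phi_i(C_i(s)_x)\,\psi_i(C_i(s)_{x'})>\frac1k. \]
\item \textbf{$M$-sparse}, for an integer $M\le|\Sigma|$. Every set $K$ of at most $M$ seeds has at most $t|K|/H$ crowded rows.
\end{itemize}

\begin{proposition}\label{prop:codes}
For all $\gamma,g,u$ as above, there are
\begin{enumerate}
\item[(a)] a uniform, decodable, $k^{u-3}$-sparse code that can be constructed and evaluated deterministically in time polynomial in $n$;
\item[(b)] a uniform, decodable, $2^{k/H^{11}}$-sparse code.
\end{enumerate}
\end{proposition}
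The proof is in Appendix \ref{apx:codes}. The randomized algorithm uses only the first two properties, and the lower bound uses only the third.

\section{Approximation Algorithms}\label{sec:alg}
\subsection{The SeededGreedy Algorithm}
Let $f$ be monotone. SeededGreedy first builds a reference set $T$ greedily, as if independent random rows could be bought in every block. It then draws a seed and buys the corresponding prefixes. These prefixes are strongly dependent across blocks, but the dependence is harmless. Prices grow so slowly that a greedy choice takes enough rows for a second sample of the same size to add little. Each prefix therefore makes one piece of $T$ nearly redundant, regardless of what happens in other blocks.

An \emph{option} is a singleton, a block, or a pair $(i,h)\in[t]\times[H]$. Singletons and blocks have their catalog prices and are their own \emph{realizations}. The pair $(i,h)$ has price $h^\gamma$, and its realization is the union of $h$ independent uniform rows of block $i$. Given $T$, the \emph{value} of an option is $\E f(Z\mid T)$, where $Z$ is its realization. Let $\rho=\rho(T)$ be the largest ratio of value to price.

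For any integer $h\ge1$, let $G_i(h)$ be the expected gain over $T$ of $h$ independent uniform rows of block $i$. Then
\begin{equation}\label{eq:G}
G_i(h)\le\rho h^\gamma\qquad\text{for all }h\ge1.
\end{equation}
For $h\le H$ this is the definition of $\rho$, and for $h>H$ it follows from $G_i(h)\le f(U_i\mid T)\le\rho H^\gamma$.

\begin{algorithm}[t]
\caption{SeededGreedy$(f)$}\label{alg:sg}
\begin{algorithmic}[1]
\STATE $T\gets\emptyset$, $\cL\gets\emptyset$
\WHILE{the options chosen so far have total price at most $t-g$}
\STATE $\cL\gets\cL\cup\texttt{DECODE}(T)$
\STATE $(o,Z)\gets\texttt{STEP}(T)$; choose option $o$; $T\gets T\cup Z$
\ENDWHILE
\FOR{each of $n/\gamma$ independent uniform seeds $s$}
\STATE form the candidate $Y(s)$, the union of the chosen options with each $(i,h)$ replaced by $P_{i,h}(s)$
\ENDFOR
\FOR{each $s\in\cL$}
\STATE form a candidate by running Sviridenko's algorithm on the catalog of $s$ with budget $t$
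\ENDFOR
\STATE \textbf{return} the candidate of largest value
\end{algorithmic}
\end{algorithm}

Alg.~\ref{alg:sg} calls the algorithm of Sviridenko \cite{S04}, a polynomial-time $(1-1/e)$-approximation for monotone submodular maximization under one budget constraint. The subroutines \texttt{STEP} and \texttt{DECODE} are described in Lemmas \ref{lem:step} and \ref{lem:decode}. The first makes the greedy choice. The second finds the few seeds whose prefixes could be much better than random rows.

\begin{theorem}\label{thm:rand}
Let $\epsi>0$, and let $\gamma$ be small enough in terms of $\epsi$. Let the code be uniform and decodable, and let $f$ be monotone and submodular. Then SeededGreedy returns a feasible set whose value is at least $(1-1/e-\epsi)\opt$ w.h.p. It uses $n^{O(1)}$ time, queries and evaluations of the code.
\end{theorem}

\begin{lemma}[\texttt{STEP}]\label{lem:step}
Given $T$, an option of some price $\kappa$ and a set $Z$ can be found in polynomial time such that, w.h.p.,
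\[
f(Z\mid T)\ge(1-16\gamma)\rho\kappa\qquad\text{and}\qquad \E_Y f(Z\mid T\cup Y)\le28\gamma\, f(Z\mid T),
\]
where $Y$ is a fresh realization of the option.
\end{lemma}
\begin{proof}
Every expectation estimated below is that of a variable in $[0,2g\rho]$. By Hoeffding's inequality, $O(ng^2/\gamma^2)$ samples give additive error at most $\gamma\rho$ w.h.p. Evaluate singletons and blocks exactly, estimate the values of the pairs, and take the option with the best estimated ratio. Pairs have price at least $1$, so this option has value at least $(1-2\gamma)\rho\kappa$. If it is a singleton or a block, let $Z$ be that set; both claims hold.

Suppose that the option is $(i,h)$. For a realization $Z$, put
\[ D(Z)=\E_Y\big[f(Z\mid T\cup Y)+f(Y\mid T\cup Z)\big]\ge0. \]
By \eqref{eq:G} and $2^\gamma\le1+\gamma$,
\[ \E D(Z)=2\big(G_i(2h)-G_i(h)\big)\le2(2^\gamma-1+2\gamma)\rho\kappa\le6\gamma\rho\kappa. \]
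Draw $n$ realizations. By Markov's inequality, one of them has $D\le12\gamma\rho\kappa$ w.h.p. The realization $Z$ with the least estimate of $D$ then has $D(Z)\le14\gamma\rho\kappa$. Since $f(Z\mid T)+f(Y\mid T\cup Z)\ge f(Y\mid T)$,
\[ f(Z\mid T)\ge G_i(h)-D(Z)\ge(1-16\gamma)\rho\kappa\ge\rho\kappa/2. \]
This is the first claim, and it gives $D(Z)\le28\gamma f(Z\mid T)$, which implies the second.
\end{proof}

\begin{lemma}[\texttt{DECODE}]\label{lem:decode}
Let $\Delta=(1+\gamma)^2\gamma^{-\gamma}+\gamma$. Given $T$, a list of seeds can be found in polynomial time such that the following holds w.h.p. If $S$ is covered within the budget by the catalog of an unlisted seed, then $f(S\mid T)\le\Delta\rho t$.
\end{lemma}
\begin{proof}
Let $\mu=\max_v f(v\mid T)\le\rho g/k$. If $\mu=0$, the empty list suffices. Otherwise, for $i\in[t]$, $h\in[H]$ and $W\subseteq U_i$, put
\[ \Phi_{i,h}(W)=f(W\mid T)+\frac hp\sum_{v\in U_i}f(v\mid T\cup W). \]
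Let $W$ be the union of $L=h/\gamma$ independent uniform rows, and expose its $Lk$ random elements one at a time. By submodularity, an element drawn in column $j$ has expected gain at least $\E\,\frac1p\sum_{y}f((i,j,y)\mid T\cup W)$. Summing gives $G_i(L)\ge\frac Lp\,\E\sum_{v\in U_i}f(v\mid T\cup W)$. Hence, by \eqref{eq:G},
\[ \E\,\Phi_{i,h}(W)\le(1+\gamma)G_i(L)\le(1+\gamma)\gamma^{-\gamma}\rho h^\gamma. \]
Let $W_{i,h}$ minimize $\Phi_{i,h}$ among $n/\gamma$ samples. By Markov's inequality, w.h.p.\ $\Phi_{i,h}(W_{i,h})\le(\Delta-\gamma)\rho h^\gamma$ for all $i,h$.

Let $z_{i,h,j}$ be the function $y\mapsto f((i,j,y)\mid T\cup W_{i,h})/\mu$ minus its mean. It takes values in $[-1,1]$. Put $e_{i,h,a}(s)=\sum_jz_{i,h,j}(C_i(s)_{a,j})$. Monotonicity and submodularity give, for every seed $s$,
\begin{equation}\label{eq:prefix}
f(P_{i,h}(s)\mid T)\le f(W_{i,h}\mid T)+\sum_{a\le h}\ \sum_{v\in R_{i,a}(s)}f(v\mid T\cup W_{i,h})
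=\Phi_{i,h}(W_{i,h})+\mu\sum_{a\le h}e_{i,h,a}(s).
\end{equation}
For all $h,a\in[H]$ and $j\ne j'$, run the decoder on the positions $(a,j),(a,j')$ with $\phi_i=z_{i,h,j}$ and $\psi_i=z_{i,h,j'}$. Return the union of the lists.

If $s$ is unlisted, expanding the square gives $\frac1t\sum_ie_{i,h,a}(s)^2\le k+k^2/k=2k$. By Cauchy--Schwarz,
\[ \mu\sum_{i,h,a}|e_{i,h,a}(s)|\le\frac{\rho g}{k}H^2t\sqrt{2k}\le\gamma\rho t. \]
Apart from these error terms in \eqref{eq:prefix}, each item of the catalog of $s$ gains at most $(\Delta-\gamma)\rho$ times its price. The lemma follows by summing over the items that cover $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rand}]
Prices lie in $[g/k,g]$. So the while loop has at most $n$ rounds, and the chosen options have total price in $(t-g,t]$. This gives feasibility and the running time. Fix an outcome of the while loop in which all subroutine calls succeed. Let $Z_r$ and $\kappa_r$ be the set and the price from round $r$, and let $T_r=Z_1\cup\dots\cup Z_r$.

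Let $O$ be covered within the budget by the catalog of $s^*$. If $s^*\in\cL$, the candidate for $s^*$ has value at least $(1-1/e)\opt$. Otherwise, Lemma \ref{lem:decode} gives $\opt-f(T_{r-1})\le\Delta\rho(T_{r-1})t$ in every round. By Lemma \ref{lem:step},
\[ \opt-f(T_r)\le\Big(1-\frac{(1-16\gamma)\kappa_r}{\Delta t}\Big)\big(\opt-f(T_{r-1})\big). \]
As $g/t\le\gamma$, the final set $T$ satisfies $f(T)\ge(1-e^{-(1-17\gamma)/\Delta})\opt$.

Now let $s$ be a uniform seed, let $Y=Y(s)$, and let $Y_r\subseteq Y$ be the item that corresponds to round $r$. Then
\[
f(Y)\ge f(T)-f(T\mid Y)\ge f(\emptyset)+\sum_r\big[f(Z_r\mid T_{r-1})-f(Z_r\mid T_{r-1}\cup Y_r)\big],
\]
where the first inequality is monotonicity, and the second follows by telescoping both terms and using $Y_r\subseteq Y$. Each bracket is nonnegative and depends on $s$ through at most one matrix $C_i(s)$. By uniformity and Lemma \ref{lem:step}, its expectation is at least $(1-\gamma)(1-28\gamma)f(Z_r\mid T_{r-1})$. Therefore $\E f(Y)\ge(1-29\gamma)f(T)$.

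Since $0\le f(Y)\le\opt$, each seed gives $f(Y)\ge\E f(Y)-\gamma\opt$ with probability at least $\gamma$. So one of the $n/\gamma$ seeds does so w.h.p. The resulting ratio tends to $1-1/e$ as $\gamma\to0$, because $\Delta\to1$.
\end{proof}

\begin{corollary}\label{cor:nonmon}
In the setting of Theorem \ref{thm:rand}, ratio $(1-1/e)/4-\epsi$ is attained w.h.p.\ in polynomial time for every nonnegative submodular function.
\end{corollary}
\begin{proof}
Draw $m=n^3/\gamma^2$ uniform subsets $N_1,\dots,N_m$ of $U$, and define
\[ \tilde f(S)=\frac1m\sum_lf(S\cap N_l),\qquad \hat f(S)=\min_{S'\supseteq S}\tilde f(S'). \]
Both functions are nonnegative and submodular. The function $\hat f$ is monotone, and it can be evaluated in polynomial time by submodular minimization \cite{Sch}. A uniform subset of $S'$ has expected value at least $\frac14\max_{A\subseteq S'}f(A)$ \cite{FMV}. Singletons are feasible, so $0\le f\le n\cdot\opt$. Hoeffding's inequality and a union bound over $S'\supseteq O$ now give $\hat f(O)\ge(1/4-\gamma)\opt$ w.h.p. Let $S$ be the output of SeededGreedy on $\hat f$. The best of the feasible sets $S\cap N_l$ has value at least $\tilde f(S)\ge\hat f(S)\ge(1-1/e-\epsi)\hat f(O)$, which suffices for $\gamma\le\epsi/2$.
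\end{proof}

\subsection{A Deterministic Algorithm from Contention Resolution}
Continuous greedy followed by a monotone $(b,c)$-balanced scheme has expected ratio $c(1-e^{-b})$, up to an arbitrarily small error \cite{CVZ}. The next theorem removes the randomness from this guarantee.

\begin{theorem}\label{thm:crs}
Let $\epsi>0$ be fixed, and let $\cI$ have a monotone $(b,c)$-balanced contention resolution scheme. There is a deterministic query algorithm that makes $n^{O_\epsi(1)}$ queries and has ratio $c(1-e^{-b})-\epsi$ for every monotone submodular function.
\end{theorem}

The full proof is in Appendix \ref{apx:crs}; its idea is as follows. A fractional point is rounded by drawing $O_\epsi(\log n)$ samples of geometrically increasing density and examining all unions of these samples. This succeeds even if the oracle sees each coin as it is tossed, unless the oracle reveals a hyperplane that separates the point from the optimum. The coins can therefore be chosen deterministically.

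\section{Hard Examples for Deterministic Algorithms}\label{sec:hard}
In the examples of this section, every seed outside a small set has a nearly optimal solution in its catalog. An adversary arranges that the seed used by a given deterministic algorithm falls in the small set.

\begin{theorem}\label{thm:lb}
Let the code be $M$-sparse, and let $1\le Q\le M/(4H^6)$. For every deterministic query algorithm with at most $Q$ queries, there is a matroid rank function $f$ on which its output has value at most $(3/g)\opt$.
\end{theorem}

Let $\ell=k/H^2$ and $\sigma=k/H^5$. Two sets \emph{touch} if they share more than $\sigma$ elements. Let $\cA$ be a family of rows of one block, no two of which touch. For subsets $X,S$ of the block and $J\subseteq\cA$, define
\[
\varphi(X,J)=|X|-\sum_{A\in J}\big(|X\cap A|-\ell\big),\qquad
r_\cA(S)=\min\Big\{k,\ \min_{X\supseteq S,\ |J|\le4H^2}\varphi(X,J)\Big\}.
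\]

\begin{lemma}\label{lem:matroid}
The function $r_\cA$ is the rank function of a matroid. Moreover:
\begin{enumerate}
\item[(i)] Every member of $\cA$ has rank at most $\ell$.
\item[(ii)] A row that touches no member of $\cA$ has rank $k$.
\item[(iii)] Let $B$ be a basis of a set $S$. If a row $A$ touches neither $B$ nor any member of $\cA$, then $B$ is still a basis of $S$ after $A$ is added to $\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $|J|\le4H^2$, then $\sigma|J|\le\ell$. Also $\sum_{A\in J}|X\cap A|\le|X\cap\bigcup J|+\sigma|J|^2/2$ by inclusion--exclusion. Hence
\begin{equation}\label{eq:phi}
\varphi(X,J)\ge\big|X\setminus\textstyle\bigcup J\big|+\ell|J|/2.
\end{equation}
Thus $r=r_\cA$ is integer-valued and monotone, with $0\le r(S)\le|S|$.

The submodular inequality for $S,S'$ is immediate if one of them has rank $k$. Otherwise, let $r(S)=\varphi(X,J)$ and $r(S')=\varphi(X',J')$. By \eqref{eq:phi}, $|J|,|J'|<2H^2$, so $|J\cup J'|\le4H^2$. The function $\varphi$ is jointly submodular, since it is a modular function minus a sum of terms $\mathbf 1[v\in X]\,\mathbf 1[A\in J]$. Therefore
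\[ r(S)+r(S')\ge\varphi(X\cup X',J\cup J')+\varphi(X\cap X',J\cap J')\ge r(S\cup S')+r(S\cap S'). \]

Claim (i) follows from $\varphi(A,\{A\})=\ell$. If $X$ contains a row as in (ii), then \eqref{eq:phi} gives $\varphi(X,J)\ge k-\sigma|J|+\ell|J|/2\ge k$.

For (iii), adding $A$ cannot raise any rank, so it suffices to show that $B$ stays independent. Let $X\supseteq B$ and $A\in J$, with $|J|\le4H^2$. Delete from $X$ those elements of $A$ that lie neither in $B$ nor in another member of $J$. This leaves $\varphi(X,J)$ unchanged, and afterwards $|X\cap A|\le\sigma|J|\le\ell$. Hence $\varphi(X,J)\ge\varphi(X,J\setminus\{A\})\ge r_\cA(B)=|B|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lb}]
The adversary maintains a set $K$ of \emph{spoiled} seeds. For each block, it maintains a family $\cA_i$ of rows and a family $\cB_i$ of recorded bases. All of these start empty. The current objective is the matroid rank function
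\[ f(S)=\sum_ir_{\cA_i}(S\cap U_i). \]
A row of block $i$ is \emph{obstructed} if it touches a member of $\cB_i$ or a row of a spoiled seed. The \emph{load} of an unspoiled seed is the number of its obstructed rows. Three invariants are kept.
\begin{enumerate}
\item[(I1)] Each $\cA_i$ consists of rows of spoiled seeds, no two of which touch. Each member of $\cB_i$ is a basis of the set for which it was recorded.
\item[(I2)] Every spoiled seed has all but at most $4t/H$ of its rows in $\bigcup_i\cA_i$.
\item[(I3)] Every unspoiled seed has load at most $2t/H$.
\end{enumerate}

\emph{Answering a query.} On query $S$, the blocks are handled one at a time. For block $i$, a basis of $S\cap U_i$ is recorded in $\cB_i$, and then the repair described below is run. The answer is the total size of these $t$ bases. When the algorithm outputs a set, the adversary picks a seed $s^*$ whose catalog covers it within the budget. If $s^*$ is unspoiled, a last repair is run, which begins by spoiling $s^*$. By (I1), the final $f$ agrees with all answers, so the algorithm produces the same output on this $f$.

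\emph{Repair.} Recording a basis raises each load by at most $H\le t/H$. So at the start of a repair, all loads are at most $3t/H$. As long as some unspoiled seed has load above $2t/H$, one such seed is spoiled and the loads are updated. This restores (I3). It is shown below that $|K|<M$ at all times.

By sparsity, every nonempty set of newly spoiled seeds contains a seed with at most $t/H$ rows crowded in that set. Place such a seed last and recurse. This gives an order $s_1,\dots,s_m$ of the newly spoiled seeds in which $s_j$ has at most $t/H$ rows crowded in $\{s_1,\dots,s_j\}$. For $j=1,\dots,m$, add to the appropriate $\cA_i$ every row of $s_j$ that is not crowded in $\{s_1,\dots,s_j\}$ and was not obstructed at the start of the repair. Such a row touches no recorded basis and no row added before it. So Lemma \ref{lem:matroid}(iii) preserves (I1). At most $3t/H+t/H$ rows of $s_j$ are omitted, which gives (I2).

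\emph{Few seeds are spoiled.} Suppose that at some moment $|K|=M$. A recorded basis $B$ touches fewer than $2H^5$ of the rows of seeds in $K$ that are not crowded in $K$. Indeed, $2H^5$ such rows would together contain more than
\[ 2H^5\sigma-\tfrac12(2H^5)^2\,k/H^{11}\ge k \]
elements of $B$, whereas $|B|\le k$. Every seed in $K$, except possibly $s^*$, had load above $2t/H$ when it was spoiled. Each row counted in that load is crowded in $K$ or touches one of the at most $tQ$ recorded bases. By sparsity,
\[ (M-1)\frac{2t}H<\frac{tM}H+2H^5tQ. \]
Thus $M-2<2H^6Q\le M/2$, which contradicts $M\ge4H^6$.

\emph{The ratio.} A singleton or a block has value at most $k/g$ times its price. These items therefore contribute at most $tk/g$ to the output. By (I2) and Lemma \ref{lem:matroid}(i), all $tH$ rows of $s^*$ together have value at most
\[ tH\ell+4tk/H=5tk/H\le tk/g. \]
So the output has value at most $2tk/g$.

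On the other hand, some seed $s$ is unspoiled, since $|K|<M\le|\Sigma|$. The set $\bigcup_iP_{i,1}(s)$ is feasible. By (I1), (I3) and Lemma \ref{lem:matroid}(ii), its value is at least $(t-2t/H)k\ge2tk/3$.
\end{proof}

The separation now follows.

\begin{theorem}\label{thm:main}
For every $\epsi>0$, there is $c_0>0$ such that the following statements hold.
\begin{enumerate}
\item[(a)] For all integers $g\ge2$ and $u\ge8$, there is an explicit constraint on $n=g^{\Theta_\epsi(u)}$ elements with two properties. A randomized algorithm running in time $n^{O(1)}$ has ratio $1-1/e-\epsi$ w.h.p.\ for all monotone submodular functions. Every deterministic query algorithm with at most $n^{u/340}$ queries has ratio at most $3/g\le3n^{-c_0/u}$ on matroid rank functions.
\item[(b)] For infinitely many $n$, there is a constraint on $n$ elements for which the same randomized ratio is attained with $n^{O(1)}$ queries, while every deterministic query algorithm with at most $2^{n^{1/200}}$ queries has ratio at most $3n^{-c_0/8}$ on matroid rank functions.
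\end{enumerate}
In both cases, randomized ratio $(1-1/e)/4-\epsi$ is attained for all nonnegative submodular functions.
\end{theorem}
\begin{proof}
Choose $\gamma$ as in Theorem \ref{thm:rand} and Corollary \ref{cor:nonmon}, and let $c_0=\gamma/2040$. Since $n\le k^{170}$, it holds that $g=k^{\gamma/(12u)}\ge n^{c_0/u}$. Apply Theorem \ref{thm:lb} to the codes of Proposition \ref{prop:codes}. For (a), $M/(4H^6)\ge k^{u-4}\ge n^{u/340}$. For (b), take $u=8$; then $M=2^{H^{85}}$ and $n^{1/200}\le H^{82}$.
\end{proof}

With $u$ fixed, part (a) gives a polynomial loss for each polynomial query budget. With $g$ fixed, it shows that any ratio above $3/g$ requires $n^{\Omega(\log n)}$ deterministic queries.

These examples also show that Theorem \ref{thm:crs} is tight up to a constant factor, even among constraints that are easy for randomized algorithms. Keeping the elements of $\lfloor t/g\rfloor$ random blocks is a monotone $\frac1{2g}$-balanced scheme for a catalog constraint, with $P=[0,1]^U$. Theorems \ref{thm:crs} and \ref{thm:main}(a) therefore give the following.

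\begin{corollary}
Fix $c\in(0,1]$, and consider monotone objectives and polynomially many queries. Over all families of constraints that have monotone $c$-balanced schemes, the supremum of the best randomized ratio divided by the best deterministic ratio is $\Theta(1/c)$.
\end{corollary}

\appendix
\section{Proof of Proposition \ref{prop:codes}}\label{apx:codes}
Let $q=p^{13}$, and let $\Tr:\F_q\to\F$ be the trace. Regard a seed as a polynomial $s(X)\in\F[X]$ of degree less than $2Hk$. Its first $Hk$ coefficients are denoted $s_x$, for $x\in[H]\times[k]$. Fix distinct elements $\theta_x\in\F$. Blocks are indexed by the $p^{41}$ triples $(\alpha,\tau,\beta)\in\F\times\F\times\F_q^3$, and both codes have the form
\[
C_{\alpha,\tau,\beta}(s)_x=\tau s_x+\Tr\big((\beta_0+\beta_1\theta_x)\,s(\beta_2)\big)+\Lambda_\alpha(s)_x .
\]
They differ in the maps $\Lambda_\alpha:\Sigma\to\F^{H\times k}$. For the explicit code, at most half of the indices are discarded.

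\subsection{Decodability}
The following argument works for any $\Lambda$. Set $\phi_i=\psi_i=0$ on discarded indices, and let $s$ be a seed that must be listed. Its correlation, averaged over all $p^{41}$ indices, exceeds $1/(2k)\ge1/p$.

Let $\omega$ be a primitive complex $p$th root of unity. Expand $\phi_i(y)=\sum_{r\ne0}\hat\phi_i(r)\omega^{ry}$, and likewise $\psi_i$. All coefficients have modulus at most $1$. For fixed $\alpha$ and $\tau$, the first and third summands of the code contribute only a phase that does not depend on $\beta$. Hence there are $\alpha,\tau$ and nonzero $r,r'\in\F$ such that
\begin{equation}\label{eq:fourier}
\big|\E_\beta\,\zeta_\beta\,\chi_{s(\beta_2)}(\beta_0,\beta_1)\big|>p^{-3},
\end{equation}
where
\[
\zeta_\beta=\hat\phi_{\alpha,\tau,\beta}(r)\,\hat\psi_{\alpha,\tau,\beta}(r'),\qquad
\chi_y(\beta_0,\beta_1)=\omega^{\Tr(\beta_0(r+r')y+\beta_1(r\theta_x+r'\theta_{x'})y)}.
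\]
The numbers $r+r'$ and $r\theta_x+r'\theta_{x'}$ are not both zero. So the $\chi_y$, for $y\in\F_q$, are distinct characters of $\F_q^2$.

The decoder tries all $\alpha,\tau,r,r'$ and computes
\[ \Gamma=\big\{(\beta_2,y):|\E_{\beta_0,\beta_1}\zeta_\beta\chi_y(\beta_0,\beta_1)|\ge p^{-3}/2\big\}. \]
By Parseval's identity, each $\beta_2$ occurs in at most $4p^6$ pairs, so $|\Gamma|\le4p^{19}$. By \eqref{eq:fourier}, the graph of $s$ contains at least $qp^{-3}/2=p^{10}/2$ points of $\Gamma$.

Given $m$ distinct points of $\F_q^2$, the algorithm of Guruswami and Sudan \cite{GS99} lists all polynomials of degree at most $d$ that pass through more than $\sqrt{dm}$ of them, in time polynomial in $m$ and $q$. Since $p>32Hk$, it holds that $p^{10}/2>\sqrt{2Hk\cdot4p^{19}}$. So $s$ is listed.

\subsection{The Explicit Code}
Regard $[H]$ and $[k]$ as subsets of $\F$. Define
\[
\lambda_{a,s}(X)=X^u\big(a+Xs(X)\big),\qquad \Lambda_\alpha(s)_{a,j}=\big(\lambda_{a,s}\bmod(X-\alpha)^u\big)(j).
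\]
Each map $C_{\alpha,\tau,\beta}$ is affine over $\F$. On the first $Hk$ coefficients, its linear part is $\tau I+B_{\alpha,\beta}$ for a matrix $B_{\alpha,\beta}$ that does not depend on $\tau$. This is singular for at most $Hk\le p/2$ values of $\tau$, and those indices are discarded. The remaining maps are surjective, so the code is uniform.

Sparsity rests on the next lemma, a form of the expansion theorem of Kalev and Ta-Shma \cite{KT}. A proof by their method is included for completeness. Put $D=3Hk$, so that $D<p$.

\begin{lemma}\label{lem:kt}
Let $\cP$ be a set of at most $Hk^{u-3}$ polynomials over $\F$ of degree at most $D$. There are at most $2ukD|\cP|$ pairs $(P,\alpha)\in\cP\times\F$ such that $P$ is congruent modulo $(X-\alpha)^u$ to another member of $\cP$.
\end{lemma}
\begin{proof}
Let $\cP\neq\emptyset$. Consider polynomials $\Psi(Y_0,\dots,Y_{u-1})$ with individual degrees less than $k$, and write $\Psi[P]=\Psi(P,P',\dots,P^{(u-1)})$. This is a polynomial in $X$ of degree less than $ukD$. Since $ukD|\cP|<k^u$, some nonzero $\Psi$ satisfies $\Psi[P]=0$ for all $P\in\cP$. Choose one of least total degree; it is not constant. Let $Y_m$ be the last variable that occurs in it, and let $\Xi=\partial\Psi/\partial Y_m$. Then $\Xi\ne0$ because $k<p$. By minimality, $\Xi[P]\ne0$ for some $P\in\cP$.

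Let $\Xi[P](\alpha)\ne0$. Suppose that $P+E\in\cP$, where $E\ne0$ vanishes at $\alpha$ to order $d\ge u$. As $d\le D<p$, the derivative $E^{(j)}$ vanishes to order exactly $d-j\ge1$ for each $j\le m$. In the Taylor expansion of $\Psi[P+E]-\Psi[P]$, the term $\Xi[P]E^{(m)}$ has order $d-m$, and every other term has larger order. This contradicts $\Psi[P+E]=\Psi[P]=0$.

So $P$ shares its residue at fewer than $ukD$ points $\alpha$. Let $N_\alpha$ be the number of distinct residues of $\cP$ at $\alpha$. Removing $P$ and applying induction gives $\sum_\alpha(|\cP|-N_\alpha)\le ukD|\cP|$. At most $2(|\cP|-N_\alpha)$ polynomials share their residue at $\alpha$, which proves the lemma.
\end{proof}

Let $|K|\le k^{u-3}$, and fix $\tau$ and $\beta$. Then $C_{\alpha,\tau,\beta}(s)_{a,j}=z_{a,s}(j)+\Lambda_\alpha(s)_{a,j}$, where $z_{a,s}$ does not depend on $\alpha$. For $J\subseteq[k]$ with $|J|=u$, let $P^J_{a,s}$ be the sum of $\lambda_{a,s}$ and the polynomial of degree less than $u$ that interpolates $z_{a,s}$ on $J$. For fixed $J$, these $H|K|$ polynomials have degree at most $D$. They are distinct, because their terms of degree at least $u$ determine $(a,s)$.

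On the columns $J$, row $a$ of seed $s$ at index $\alpha$ lists the values of $P^J_{a,s}\bmod(X-\alpha)^u$. So two rows that agree on $J$ have congruent polynomials. By Lemma \ref{lem:kt}, at most $2ukDH|K|$ triples $(\alpha,a,s)$ give a row that agrees on $J$ with another row of its block.

A crowded row agrees with another row on more than $k/H^{11}\ge2u$ columns. A uniformly random $J$ lies within these columns with probability at least $(2H^{11})^{-u}\ge1/k$. Averaging over $J$, the number of crowded rows for this $(\tau,\beta)$ is at most
\[ 2uk^2DH|K|=6uH^2k^3|K|\le p|K|/(2H). \]
Summing over the $p^{40}$ pairs $(\tau,\beta)$ gives at most $t|K|/H$. This proves part (a).

\subsection{The Random Code}
Keep all $t=p^{41}$ indices, and choose the matrices $\Lambda_\alpha(s)$ independently and uniformly. For fixed $i$ and $y$, the number of seeds with $C_i(s)=y$ is binomial with mean $p^{Hk}$. By the Chernoff bound, uniformity fails with probability at most $tp^{Hk}\exp(-\gamma^2p^{Hk}/2)<1/4$.

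Put $w=k/H^{11}$ and $M=2^w$. Fix $\tau$, $\beta$, and a set $K$ of $m$ seeds, where $1\le m\le M$. The $pHm$ rows indexed by $(\alpha,a,s)$ are independent and uniform. Expose them in lexicographic order or in its reverse. Call a row \emph{late} if it shares more than $w$ elements with an earlier row. Given the past, a row is late with probability at most $HM(k/p)^w\le p^{-w/2}$. So more than $pm/(2H)$ rows are late with probability at most
\[ 2^{pHm}\,p^{-wpm/(4H)}\le p^{-pm}. \]
The sum of this bound over both orders and all $\tau,\beta,K$ is at most $\sum_{m\ge1}2p^{40+2Hkm-pm}<1/4$. Every crowded row is late in one of the two orders. Outside the bad events, $K$ therefore has at most $p^{40}\cdot pm/H=tm/H$ crowded rows. This proves part (b). \qed

\section{Proof of Theorem \ref{thm:crs}}\label{apx:crs}
The notation of this appendix is independent of Section \ref{sec:cat}. Let $\eta=\epsi/18$, and assume $b,c>10\eta$, since otherwise there is nothing to prove. Discard elements that lie in no feasible set, and subtract $f(\emptyset)$ from $f$. Let $\mu=\max_vf(v)$, so that $\mu\le\opt\le n\mu$; assume $\mu>0$. Given $x\in P$ and a target $\nu\ge\mu$, call a set $S$ a \emph{cut} if
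\[ f(S)+\sum_vx_vf(v\mid S)<(1-\eta)\nu. \]

\begin{lemma}\label{lem:round}
Given $x$ and $\nu$, a deterministic query algorithm with $n^{O_\eta(1)}$ queries finds a cut or a feasible set of value at least $(c(1-e^{-b})-17\eta)\nu$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:crs}]
Try each target $\nu=(1+\eta)^j\mu$ in $[\mu,n\mu]$. Start with $x=0$ and apply Lemma \ref{lem:round}. If it returns a cut $S$, let $w_v=f(v\mid S)$, replace $x$ by the Euclidean projection of $x+\eta w/(n\nu)$ onto $P$, and repeat. Abandon the target once more than $n^2/\eta^2$ cuts have been found. Return the best feasible set obtained.

Consider the target with $\nu\le\opt<(1+\eta)\nu$. Since $f(S)+w\cdot\mathbf 1_O\ge\nu$, each cut satisfies $w\cdot(\mathbf 1_O-x)>\eta\nu$. Also $\|w\|^2\le n\nu^2$. So each update lowers $\|x-\mathbf 1_O\|^2$, which is initially at most $n$, by more than $\eta^2/n$. This target therefore yields a feasible set, whose value is at least $(c(1-e^{-b})-18\eta)\opt$.
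\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Let $\delta=\eta^3$ and $\theta=\eta^6/2$. Let $N=O_\eta(\log n)$ be least with $(1+\theta)^{N-1}\ge2n$. Define $\lambda_1,\dots,\lambda_N$ by $\lambda_{r+1}=(1+\theta)\lambda_r$ and $\delta\sum_r\lambda_r=b-2\eta$. Then $\lambda_N\le2\theta/\delta=\eta^3$ and $\lambda_1\le1/(2n)$.

\emph{A game.} The algorithm builds sets $W_1,\dots,W_N$ in turn. For each $r$, it goes through $U$ in a fixed order and decides whether each element joins $W_r$. At the start and after every decision, it queries $f(S)$ and all $f(S\cup\{v\})$, for every union $S$ of some of the current sets $W_j$. This takes $O(2^NNn^2)$ queries in total.

For $\xi\subseteq[N]$, let $R_\xi=\bigcup_{r\in\xi}W_r$. Give each element of $R_\xi$ a weight equal to its marginal gain at the moment it entered this union. By submodularity, the value of any subset of $R_\xi$ is at least its weight. Let $Y$ be the largest weight of a feasible subset of any $R_\xi$. The answers determine $Y$ and a set that attains it.

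The algorithm wins if one of the examined unions is a cut, or if $Y\ge(c(1-e^{-b})-17\eta)\nu$. The oracle sees each decision as it is made. It may give any answers that remain consistent with some monotone submodular function having $f(\emptyset)=0$ and singleton values at most $\nu$. The game has a bounded number of moves, so one player has a winning strategy. A winning strategy for the algorithm proves the lemma.

Suppose instead that the oracle has a winning strategy, and fix it. A \emph{sample of intensity $\lambda$} contains each $v$ independently with probability $1-e^{-\lambda x_v}$; intensities add under independent unions. Let the algorithm make $W_r$ an independent sample of intensity $\lambda_r$, and put $p_{v,r}=1-e^{-\lambda_rx_v}$. Then $(1-\eta)\lambda_rx_v\le p_{v,r}\le\lambda_rx_v$. Elements with $x_v=0$ are ignored. It will be shown that $\E Y$ reaches the winning threshold, which is a contradiction.

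Below, $\E$ refers to the coins of the algorithm, and $\cF_r$ is generated by $W_1,\dots,W_r$. The symbol $\E_\xi$ refers to a random $\xi$ that contains each index independently with probability $\delta$. Write $R_{<r}=R_{\xi\cap[r-1]}$, and let $W_{r,<v}$ be the part of $W_r$ that precedes $v$. Define
\[ m_{v,r}=\E_\xi f(v\mid R_{<r}),\qquad w_{v,r}=\E_\xi f(v\mid R_{<r}\cup W_{r,<v}). \]
The function $f$ may depend on all the coins. However, $m_{v,r}$ is $\cF_{r-1}$-measurable, and $w_{v,r}$ is determined before the coin for $(v,r)$ is tossed, because the relevant values have been queried by then. Moreover, $w_{v,r}\le m_{v,r}$ and $m_{v,r+1}\le m_{v,r}$. Put
\[
d_r=\delta\sum_vp_{v,r}\E w_{v,r},\quad G_r=\sum_{j\le r}d_j,\quad G=G_N,\qquad a_r=\delta\lambda_r\sum_vx_v\E m_{v,r},\quad A=\sum_ra_r .
\]
By telescoping, $d_r=\delta\,\E\E_\xi f(W_r\mid R_{<r})$ and $G_{r-1}=\E\E_\xi f(R_{<r})$.

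\emph{Bounds on $G$ and $A$.} Let $y_r=\sum_vx_v\E\E_\xi f(v\mid R_{<r}\cup W_r)$. Submodularity gives $d_r\ge(1-\eta)\delta\lambda_ry_r$. The oracle never reveals a cut, so $y_r\ge(1-\eta)\nu-G_{r-1}-d_r/\delta$. Together with $d_r\ge0$, these imply $d_r\ge(1-2\eta)\delta\lambda_r((1-\eta)\nu-G_{r-1})$. Hence
\begin{equation}\label{eq:Glb}
G\ge(1-\eta)\big(1-e^{-(1-2\eta)(b-2\eta)}\big)\nu\ge(1-e^{-b}-5\eta)\nu.
\end{equation}
Conditioning on whether $r\in\xi$ gives
\[ a_{r+1}=(1+\theta)\big((1-\delta)a_r+\delta^2\lambda_ry_r\big)\le(1-\delta/2)a_r+2\delta d_r. \]
Summing over $r$ and using $a_1\le\delta\nu/2$ yields
\begin{equation}\label{eq:Aub}
A\le\nu+4G.
\end{equation}

\emph{Survival probabilities.} Let $D$ be an auxiliary sample whose intensity is uniform in $[0,\eta]$. Define
\[ q_v(R)=\Pr\big[v\in\pi_{bx}(R\cup D\cup\{v\})\big], \]
which is nonincreasing in $R$. Adding an independent sample of intensity $\lambda$ shifts the intensity of $D$ by $\lambda$, and so changes its distribution by at most $\lambda/\eta$ in total variation.

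Let $Q_v=\E_\xi q_v(R_\xi)$. Let $Q^+_{v,r}$ and $Q^-_{v,r}$ be the same average conditioned on $r\in\xi$ and on $r\notin\xi$, respectively. With $\Gamma_{v,r}=Q^-_{v,r}-Q^+_{v,r}\in[0,1]$, it follows that
\begin{equation}\label{eq:infl}
Q_v=Q^-_{v,r}-\delta\Gamma_{v,r},\qquad \E[\Gamma_{v,r}\mid\cF_{r-1}]\le\lambda_r/\eta\le\eta^2.
\end{equation}
The total intensity $\sum_{r\in\xi}\lambda_r$ has mean $b-2\eta$ and variance at most $\lambda_N\le\eta^3$. By Chebyshev's inequality, it exceeds $b-\eta$ with probability at most $\eta$. When it does not, $R_\xi\cup D$ is a sample of intensity at most $b$. Since the scheme is monotone and balanced, $\E Q_v\ge c-\eta$.

Consider the martingale $X_{v,r}=\E[Q_v\mid\cF_r]-\E Q_v$. The quantity $Q^-_{v,r}$ does not depend on $W_r$. So by \eqref{eq:infl}, the $r$th increment has conditional variance at most $\delta^2\E[\Gamma_{v,r}^2\mid\cF_{r-1}]\le\delta^2\lambda_r/\eta$. Therefore
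\[ \E[m_{v,r+1}X_{v,r}^2]\le\E[m_{v,r}X_{v,r}^2]\le\E[m_{v,r}X_{v,r-1}^2]+\frac{\delta^2\lambda_r}{\eta}\E m_{v,r}. \]
By induction, for every $r$,
\begin{equation}\label{eq:var}
\sum_vx_v\E[m_{v,r}X_{v,r-1}^2]\le\delta A/\eta=\eta^2A.
\end{equation}

\emph{The expected weight.} The set $\pi_{bx}(R_\xi\cup D)\cap R_\xi$ is feasible, so $Y$ is at least its average weight. Fix all coins. Given $r\in\xi$, both $f(v\mid R_{<r}\cup W_{r,<v})$ and $q_v(R_\xi)$ are nonincreasing in $\xi$. They are positively correlated by the Harris--FKG inequality, and hence
\[ Y\ge\delta\sum_r\sum_{v\in W_r}w_{v,r}Q^+_{v,r}. \]
Neither $w_{v,r}$ nor $Q^+_{v,r}$ depends on the coin for $(v,r)$. Thus $\E Y\ge\delta\sum_{r,v}p_{v,r}\E[w_{v,r}Q^+_{v,r}]$.

Now $\E[Q^-_{v,r}\mid\cF_r]=\E[Q^-_{v,r}\mid\cF_{r-1}]\ge c-\eta+X_{v,r-1}$, and $w_{v,r}$ is $\cF_r$-measurable. Combining this with \eqref{eq:infl}, $0\le w_{v,r}\le m_{v,r}$ and $|X|\le\eta+X^2/\eta$ gives
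\[
\E[w_{v,r}Q^+_{v,r}]\ge(c-2\eta)\E w_{v,r}-\frac1\eta\E[m_{v,r}X_{v,r-1}^2]-\eta^2\E m_{v,r}.
\]
Multiply by $\delta p_{v,r}$ and sum, using $p_{v,r}\le\lambda_rx_v$ and $\delta\sum_r\lambda_r\le1$. By \eqref{eq:var}, \eqref{eq:Aub} and \eqref{eq:Glb}, in this order,
\[
\E Y\ge(c-2\eta)G-2\eta A\ge(c-10\eta)G-2\eta\nu\ge\big(c(1-e^{-b})-17\eta\big)\nu.
\]
So some sequence of decisions defeats the strategy of the oracle, which is the required contradiction.
\end{proof}

\end{document}
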